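\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\hilb}{Hilb}
\DeclareMathOperator{\Lex}{Lex}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hf}{\mathsf{h}}
\newcommand{\hp}{\mathsf{p}}
\newcommand{\hq}{\mathsf{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\llrr}[1]{\langle #1 \rangle}
\newcommand{\defn}[1]{\emph{\bfseries #1}}
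\newcommand{\propM}[1]{\textup{(M$_{#1}$)}}
\newcommand{\propD}[1]{\textup{(D$_{#1}$)}}

\begin{document}

\begin{abstract}
  We classify the Hilbert functions of homogeneous ideals that contain
  a nonsingular form of given degree, in characteristic $0$.  This
  determines the Hilbert polynomials of subschemes of smooth
  hypersurfaces and yields analogues of the bounds of Gotzmann and
  Castelnuovo in all dimensions.  The proof shows that a Macaulay-type
  inequality in all degrees is equivalent to a congruence on Hilbert
  polynomials, which follows from the Lefschetz hyperplane theorem.
\end{abstract}

\title{Macaulay's Theorem on Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Much of what is known about all Hilbert schemes $\hilb^{\hp}(\PP^n)$
at once rests on Macaulay's theorem \cite{Mac}: each homogeneous ideal
of $S := \kk[x_0, \dotsc, x_n]$ has the Hilbert function of a
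lex-segment ideal.  The nonempty Hilbert schemes are thereby indexed
by partitions.  The partition bounds the regularity of the
parametrized schemes \cite{Go}, and it decides whether the Hilbert
scheme has one Borel-fixed point \cite{St20}, has two \cite{Ra, St21},
or is smooth \cite{SS}.  For most other ambient varieties, even the
first step of this program is missing.  Here we take that step for
smooth hypersurfaces of every degree and dimension.

Let $\kk$ be algebraically closed of characteristic $0$ and let $e \ge
2$.  By Macaulay's theorem, the ideals containing some nonzero form of
degree $e$ have the same Hilbert functions as the ideals $\llrr{x_0^e}
+ L$, with $L$ a lex-segment ideal.  Our main result says that
requiring the form to be nonsingular moves the power to the middle
variable.

\begin{theorem}
  \label{thm:main1}
  Let $f \in S$ be a nonsingular form of degree $e$, where $n \ge 1$.
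  Every homogeneous ideal containing $f$ has the same Hilbert function
  as
  \[
  \llrr{x_{\lfloor n/2 \rfloor}^{\,e}} + L,
  \]
  for some lex-segment ideal $L \subseteq S$.  When $f$ is the Fermat
  form, all of these Hilbert functions occur.
\end{theorem}

Write $\hq_b(t) := \binom{t+b+1}{b+1} - \binom{t+b+1-e}{b+1}$ for the
Hilbert polynomial of a $b$-dimensional hypersurface of degree $e$.
Gotzmann expressions and Gotzmann's regularity theorem take the
following form on a smooth hypersurface.

\begin{theorem}
  \label{thm:main2}
  Let $X \subset \PP^n$ be a smooth hypersurface of degree $e$, where
  $n \ge 2$, and set $m := \lfloor \frac{1}{2} \dim X \rfloor$.  The
  Hilbert polynomial of any closed subscheme $Z \subsetneq X$ has a
  unique expression
  \begin{equation}
    \label{eq:gotzmann}
    \hp(t) = \sum_{k=1}^{s} \hq_{b_k}(t-k+1) + \sum_{k=s+1}^{r}
    \binom{t + b_k - k + 1}{b_k},
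  \end{equation}
  where $n-2 \ge b_1 \ge \dotsb \ge b_s \ge m \ge b_{s+1} \ge \dotsb
  \ge b_r \ge 0$ and fewer than $e$ of $b_{s+1}, \dotsc, b_r$ equal
  $m$.  The ideal sheaf of $Z$ in $\PP^n$ is $\max(r, s+e-1)$-regular.
  When $X$ is the Fermat hypersurface, $\hilb^{\hp}(X)$ is nonempty
  for every such $\hp$.
\end{theorem}

Both results come from Theorem~\ref{thm:equivalence}, which applies to
any form $f$ over any field of characteristic $0$.  It states that the
ideals $\llrr{x_j^e} + L$ account for all Hilbert functions on the
hypersurface if and only if the Hilbert polynomials of its subschemes
satisfy a congruence.  The proof cuts by generic hyperplanes, defined
over function fields, so that the congruence is inherited.  For a
hypersurface in $\PP^j$, the growth bounds attached to $x_{j-1}^e$ and
to $x_j^e$ differ by at most $1$.  If a linear system attains the
weaker bound and misses the stronger one, then its growth persists,
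and the Hilbert polynomial of its base scheme violates the congruence.

Analogues of Macaulay's theorem are known for various monomial and
toric rings, notably quotients by pure powers \cite{CL} and Veronese
rings \cite{GMP}; Caviglia and Kummini \cite{CK} give a general
framework.  The Eisenbud--Green--Harris conjecture, proved in
characteristic $0$ in the preprint \cite{OAI}, takes account of the
degrees of a regular sequence but not of its singularities; for one
form it is Macaulay's bound.  On plane curves, our statement is a
version of classical results on linear series \cite{GP, Ha}.  We
borrow the induction on hyperplane sections from Green \cite{Gr} and
from \cite{CK}.  The idea of playing maximal growth against uniform
position appears in \cite{BGM}.  What is new here is the use of
congruences on whole Hilbert polynomials, which allows such an
argument to be repeated up to the middle dimension.

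For curves on threefolds, Theorem~\ref{thm:main2} amounts to a sharp
genus bound (Corollary~\ref{cor:castelnuovo}).  Bounds of this kind
matter in curve counting and have been obtained by wall-crossing, for
the quintic and other threefolds satisfying the Bayer--Macr\`i--Toda
inequality \cite{LR, AFKPS}.  For more general threefolds, see
\cite{Liu, DRS, LLPZ}.  Our argument uses no stability conditions,
applies in every dimension, and controls the entire Hilbert function.

\subsection*{Conventions}

In Sections~\ref{ch:background}--\ref{ch:classify}, $\kk$ is an
arbitrary field of characteristic $0$, unless stated otherwise.  We
fix $e \ge 2$ and a nonzero form $f \in S_e$, and we set $R :=
S/\llrr{f}$ and $X := \operatorname{Proj} R$.  Subschemes are closed
and defined over $\kk$.  We write $\hf_Z$ and $\hp_Z$ for the Hilbert
function and polynomial of the coordinate ring of $Z$, and $\nabla
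\hp(t) := \hp(t) - \hp(t-1)$.  The symbol $\succ$ denotes
lexicographic order, on exponent vectors and on monomials, with $x_0
\succ \dotsb \succ x_n$.

\section{Background}
\label{ch:background}

This section collects the combinatorics of lexicographic order modulo
a power of one variable.

\subsection{Segments and Shadows}

For $0 \le j \le n$, let $\Gamma^n_j := S/\llrr{x_j^e}$.  This ring
has the same Hilbert function as $R$.  Its \defn{monomials} are those
of $S$ not divisible by $x_j^e$.  A \defn{segment} of degree $d$ is a
set $L$ consisting of the $|L|$ largest monomials of $\Gamma^n_j$ of
degree $d$.  Its \defn{shadow} $L^+$ is the set of monomials of
$\Gamma^n_j$ of the form $x_i v$, with $v \in L$.  We write $L^{[t]}$
for the $t$-fold iterated shadow.  If $j < n$, then the members of $L$
not divisible by $x_n$ form a segment $\overline{L}$ of
$\Gamma^{n-1}_j$.

For a monomial $v \neq 1$, let $v^-$ be the quotient of $v$ by the
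last variable dividing it.

\begin{lemma}
  \label{lem:shadow}
  Let $L$ be a segment of $\Gamma^n_j$.
  \begin{enumerate}
  \item If $v \succeq w$ have the same positive degree, then $v^-
    \succeq w^-$.
  \item A monomial $v$ of $\Gamma^n_j$ lies in $L^+$ if and only if
    $v^- \in L$.  Hence $L^+$ is a segment.
  \item If $j < n$, then $L^+ = x_n L \sqcup \overline{L}{}^+$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (i), suppose that the exponents of $v \succ w$ first differ at
  $x_k$.  Then $w$ involves a later variable, so $w^-$ and $w$ have
  the same exponents through $x_k$.  If $v$ also involves a later
  variable, or if the exponents of $x_k$ differ by at least $2$, then
  $v^- \succ w^-$.  Otherwise $v^- = w^-$.  For (ii), note that $v^-
  \succeq v/x_i$ whenever $x_i$ divides $v$.  Part (iii) follows from
  (ii).
\end{proof}

Given a subspace $V \subseteq R_d$, let $\Lex_j(V)$ be the segment of
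$\Gamma^n_j$ of degree $d$ and size $\dim V$.  We study the following
property of $R$:
\begin{enumerate}[leftmargin=2cm]
\item[\propM{j}] $\dim R_1 V \ge |\Lex_j(V)^+|$, for all $d \ge 0$ and
  all subspaces $V \subseteq R_d$.
\end{enumerate}
An ideal of $\Gamma^n_j$ is \defn{lexicographic} if each of its graded
pieces is spanned by a segment.

\begin{lemma}
  \label{lem:Mj}
  The ring $R$ satisfies \propM{j} if and only if every homogeneous
  ideal of $R$ has the Hilbert function of a lexicographic ideal of
  $\Gamma^n_j$.  These lexicographic ideals are precisely the images
  of the lex-segment ideals of $S$.
\end{lemma}

\begin{proof}
  If \propM{j} holds and $I \subseteq R$ is homogeneous, then
  $\Lex_j(I_d)^+ \subseteq \Lex_j(I_{d+1})$, so these segments span an
  ideal.  For the converse, consider the ideal generated by $V$.  The
  image of a lex-segment ideal of $S$ is clearly lexicographic.  In
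  the other direction, every segment is the image of a lex-segment of
  $S$, and an ideal of $S$ generated by lex-segments is a lex-segment
  ideal.
\end{proof}

\subsection{Hilbert Polynomials}

Suppose that $j < n$.  For $a = (a_0, \dotsc, a_{n-1}) \in \NN^n$ with
$a_j < e$, let $\Lambda(a) \subseteq \Gamma^n_j$ be the lexicographic
ideal spanned by the monomials whose vector of exponents of $x_0,
\dotsc, x_{n-1}$ is $\succeq a$.  Let $\hf_a$ and $\hp_a$ be the
Hilbert function and polynomial of $\Gamma^n_j/\Lambda(a)$.  Set
\[
r := a_0 + \dotsb + a_{n-1}, \qquad s := a_0 + \dotsb + a_{j-1},
\qquad \rho(a) := \max(r, s+e-1).
\]

\begin{lemma}
  \label{lem:lexpoly}
  Let $j < n$.
  \begin{enumerate}
  \item Each nonzero lexicographic ideal of $\Gamma^n_j$ is contained
    in some $\Lambda(a)$ and agrees with it in large degrees.  The
    polynomial $\hp_a$ determines $a$.
  \item The polynomial $\hp_a$ is given by \eqref{eq:gotzmann}, where
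    the list $b_1, \dotsc, b_r$ consists of $a_l$ copies of $n-l-2$
    for each $l < j$, followed by $a_l$ copies of $n-l-1$ for each $l
    \ge j$.
  \item We have $\hf_a(t) = \hp_a(t)$, for $t \ge \rho(a) - 1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (i), let $a$ be the least vector of exponents of $x_0, \dotsc,
  x_{n-1}$ occurring in the ideal.  Then the ideal contains $x^a
  x_n^k$ for all $k \gg 0$, and the first claim follows.  Distinct
  ideals $\Lambda(a)$ are nested and differ in all large degrees,
  which gives the second.

  A monomial outside $\Lambda(a)$ is uniquely the product of
  $x_0^{a_0} \dotsb x_{l-1}^{a_{l-1}} x_l^{c}$, where $0 \le c < a_l$,
  with a monomial of $\Gamma^n_j$ in $x_{l+1}, \dotsc, x_n$.  The $r$
  possible first factors have degrees $0, 1, \dotsc, r-1$.  If $l <
  j$, then there are $\hq_{n-l-2}(i)$ second factors of degree $i$,
  for all $i \ge e-1$.  If $l \ge j$, then there are
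  $\binom{i+n-l-1}{n-l-1}$, for all $i \ge 0$.  This proves (ii) and
  (iii).
\end{proof}

Let $\cQ := \bigoplus_{b \ge 0} \ZZ \hq_b$.  As $\hq_0 = e$ and
$\nabla \hq_b = \hq_{b-1}$ for $b \ge 1$, the group $\cQ$ is stable
under $\nabla$, hence under integer translations of $t$.  The
constants in $\cQ$ are the multiples of $e$.  The congruence mentioned
in the introduction is the following property of $R$:
\begin{enumerate}[leftmargin=2cm]
\item[\propD{j}] $\nabla^{n-j} \hp_Z \in \cQ$, for all subschemes $Z
  \subseteq X$.
\end{enumerate}
Note that \propD{j} implies \propD{k}, for all $k \le j$.

\subsection{The Last Two Variables}

We now compare $\Gamma^n_{n-1}$ with $\Gamma^n_n$, for $n \ge 1$.  In
either ring, the monomials of degree $d$ in which $x_0, \dotsc,
x_{n-2}$ have exponent vector $\beta \in \NN^{n-1}$ form the
\defn{block} of $\beta$.  It has $\min(d - |\beta| + 1, e)$ members,
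where $|\beta| \le d$ is the sum of the entries.  A nonempty segment
has \defn{type} $(\beta, \sigma)$ if it consists of the blocks of all
$\gamma \succ \beta$ and the $\sigma \ge 1$ largest members of the
block of $\beta$.  It is \defn{long} if $d - |\beta| \ge e-1$.
Segments of $\Gamma^n_{n-1}$ and $\Gamma^n_n$ of the same degree have
the same size if and only if they have the same type.

\begin{lemma}
  \label{lem:blocks}
  Let $j \in \{n-1, n\}$, and let $L$ be a segment of $\Gamma^n_j$ of
  degree $d$ and type $(\beta, \sigma)$.
  \begin{enumerate}
  \item The shadow $L^+$ has type $(\beta, \sigma')$, where
    \[
    \sigma' =
    \begin{cases}
      \sigma + 1 & \text{if $L$ is not long,} \\
      \sigma & \text{if $L$ is long and $j = n-1$,} \\
      \min(\sigma+1, e) & \text{if $L$ is long and $j = n$.}
    \end{cases}
    \]
  \item Let $L$ be long and $j = n-1$.  If $n \ge 2$, then
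    $\overline{L}$ is a long segment of $\Gamma^{n-1}_{n-1}$ of type
    $(\beta', e)$, where $\beta'$ is $\beta$ without its last entry.
    If $n = 1$, then $\overline{L}$ spans $(\Gamma^0_0)_d$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The segment $L^+$ meets no block of any $\gamma \prec \beta$.  Its
  members in the block of $\beta$ arise from the last $\sigma$ members
  of $L$ on multiplying by $x_{n-1}$ and $x_n$.  There are $\sigma+1$
  such products in $S$.  One of them is divisible by $x_j^e$ exactly
  when $L$ is long and either $j = n-1$ or $\sigma = e$, and no more
  than one ever is.  This gives (i).

  For (ii), consider a monomial $x^\gamma x_{n-1}^c$ of degree $d$,
  where $\gamma \in \NN^{n-1}$ and $c \le e-1$.  If $\gamma = \beta$,
  then it is the largest member of its block.  Thus it lies in $L$ if
  and only if $\gamma \succeq \beta$, which is automatic for $n = 1$.
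  For $n \ge 2$, we have $|\gamma| \ge d-e+1 \ge |\beta|$, so $\gamma
  \succeq \beta$ is equivalent to $\gamma' \succeq \beta'$.  Finally,
  $d - |\beta'| \ge e-1$.
\end{proof}

\section{Generic Hyperplane Sections}
\label{ch:sections}

Let $n \ge 1$, let $\kk' := \kk(u_0, \dotsc, u_n)$ be a purely
transcendental extension, and set $\ell := u_0 x_0 + \dotsb + u_n
x_n$.  We write $R'$, $V'$, $I'$ for extensions of scalars to $\kk'$.
Associated primes of modules extended from $\kk$ are themselves
extended, and an extended ideal that contains $\ell$ contains every
$x_i$.  Hence $\ell$ is a nonzerodivisor on $R'$, and on the extended
coordinate ring of each subscheme $Z \subseteq X$.

The \defn{generic section} of $R$ is $\overline{R} := R'/\llrr{\ell}$.
It is the quotient of $\kk'[x_0, \dotsc, x_{n-1}]$ by a nonzero form
of degree $e$.  The generic section $\overline{Z} \subseteq
\overline{X}$ of $Z$ has Hilbert polynomial $\nabla \hp_Z$.  We always
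regard $\overline{R}$ as an algebra over $\kk'$; the next lemma would
fail over its algebraic closure.

\begin{lemma}
  \label{lem:descent}
  If $j < n$ and $R$ satisfies \propD{j}, then so does $\overline{R}$.
\end{lemma}

\begin{proof}
  The subscheme $E \subset X \times \mathbb{A}^{n+1}$ defined by $\sum
  u_i x_i = 0$ is a vector bundle over $X$, and $\overline{X}$ is the
  generic fibre of $E \to \mathbb{A}^{n+1}$.  Write $G_0$ for the
  Grothendieck group of coherent sheaves.  Pullback $G_0(X) \to
  G_0(E)$ to a vector bundle is an isomorphism \cite[\S 7,
    Proposition~4.1]{Qu}.  Restriction $G_0(E) \to G_0(\overline{X})$
  is surjective, because coherent sheaves extend from the generic
  fibre.  The classes $[\cO_Z]$ generate $G_0(X)$, and they map to the
  classes $[\cO_{\overline{Z}}]$.  Therefore the Hilbert polynomial of
  any subscheme of $\overline{X}$ is an integer combination of
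  polynomials $\nabla \hp_Z$.  Now apply $\nabla^{n-1-j}$.
\end{proof}

Property \propM{j} passes in the opposite direction.  The following is
a variant of Green's restriction theorem \cite{Gr} and of the
extension theorem of \cite{CK}.

\begin{proposition}
  \label{prop:lift}
  Suppose that $j < n$ and that $\overline{R}$ satisfies \propM{j}.
  Let $V \subseteq R_d$ be a subspace, let $\overline{V} \subseteq
  \overline{R}_d$ be the image of $V'$, and set $I := \llrr{V}$ and $L
  := \Lex_j(V)$.  Then $\Lex_j(\overline{V}) \supseteq \overline{L}$
  and
  \begin{equation}
    \label{eq:chain}
    \dim R_1 V = \dim (I' : \ell)_d + \dim \overline{R}_1 \overline{V}
    \ge |L| + |\Lex_j(\overline{V})^+| \ge |L| + |\overline{L}{}^+| =
    |L^+|.
  \end{equation}
  In particular, $R$ satisfies \propM{j}.
\end{proposition}

\begin{proof}
  For $0 \le i \le d$, let $W_i := \{ g \in R'_{d-i} \mid \ell^i g \in
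  V' \}$, and let $\overline{W}_i$ be its image in $\overline{R}$.
  Since $W_i \cap \ell R' = \ell W_{i+1}$, we have $\dim V = \sum_i
  \dim \overline{W}_i$.  The derivations $\partial_k :=
  \partial/\partial u_k$ of $R'$ preserve $V'$, because $V$ is defined
  over $\kk$.  For $g \in W_{i+1}$, this gives
  \[
  \partial_k (\ell^{i+1} g) = \ell^i \bigl( (i+1) x_k g + \ell \,
  \partial_k g \bigr) \in V'.
  \]
  As $i+1$ is invertible, it follows that $\overline{R}_1
  \overline{W}_{i+1} \subseteq \overline{W}_i$.  By \propM{j}, the
  segments $L_i := \Lex_j(\overline{W}_i)$ of $\Gamma^{n-1}_j$ satisfy
  $L_{i+1}^+ \subseteq L_i$.

  Suppose that there exists $w \in \overline{L} \setminus L_0$.  Let
  $w_i$ be obtained from $w$ by applying $v \mapsto v^-$ exactly $i$
  times.  Then $w_i \notin L_i$, so each $v \in L_i$ satisfies $v
  \succ w_i$.  Lemma~\ref{lem:shadow}(i) now forces $v x_n^i \succ w$.
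  We have thus found $\sum_i |L_i| = |L|$ distinct monomials larger
  than $w \in L$, which is impossible.  Hence $\overline{L} \subseteq
  L_0 = \Lex_j(\overline{V})$.

  The surjection $I'_{d+1} \to \overline{R}_1 \overline{V}$ has kernel
  $\ell \, (I' : \ell)_d$, which gives the first equality in
  \eqref{eq:chain}.  The rest follows from $(I' : \ell)_d \supseteq
  V'$, from \propM{j} for $\overline{R}$, and from
  Lemma~\ref{lem:shadow}(iii).
\end{proof}

We also need to understand equality in \eqref{eq:chain}.  An ideal $I$
generated in degree $d$ in a standard graded algebra $A$ is
\defn{linearly presented} if the kernel of some surjection $A(-d)^N
\to I$ is generated in degrees at most $d+1$.  The same then holds for
every such surjection.  The next lemma is a standard lifting argument;
cf.\ \cite{BS}.

\begin{lemma}
  \label{lem:syzygies}
  Let $\ell \in A_1$ be a nonzerodivisor, and let $I \subseteq A$ be
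  generated in degree $d$.  Suppose that $(I : \ell)_d = I_d$ and that
  the image $\overline{I}$ of $I$ in $A/\llrr{\ell}$ is linearly
  presented.  Then $I$ is linearly presented, and $(I : \ell)_t = I_t$
  for all $t \ge d$.
\end{lemma}

\begin{proof}
  Let $\pi \colon F = A(-d)^N \to I$ be given by a basis of $I_d$.
  Let $M$ be its kernel, and let $\overline{M}$ be the kernel of
  $F/\ell F \to \overline{I}$.  If $y \in F_{d+1}$ represents an
  element of $\overline{M}$, then $\pi(y) = \ell g$ for some $g \in (I
  : \ell)_d = I_d$.  Writing $g = \pi(z)$, we get $y - \ell z \in M$.
  Thus $M_{d+1}$ maps onto $\overline{M}_{d+1}$, so $A \cdot M_{d+1}$
  maps onto $\overline{M}$ in all degrees greater than $d$.

  Let $t \ge d$, and suppose that $y \in F_{t+1}$ satisfies $\pi(y) =
  \ell g$.  By the above, $y \in A \cdot M_{d+1} + \ell z$ for some $z
  \in F_t$, and then $g = \pi(z)$.  This shows that $(I : \ell)_t =
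  I_t$.  Taking $g = 0$ shows that $M_{t+1} \subseteq A \cdot M_{d+1}
  + \ell M_t$.  As $M_d = 0$, the module $M$ is generated by
  $M_{d+1}$.
\end{proof}

\begin{proposition}
  \label{prop:persistence}
  Suppose that, for each $k < n$, the iterated generic section of $R$
  in $\PP^k$ satisfies \propM{k}.  Let $V \subseteq R_d$ be a nonzero
  subspace such that $L := \Lex_{n-1}(V)$ is long and $\dim R_1 V =
  |L^+|$.  Then $I := \llrr{V}$ is linearly presented over $R$, and
  $\dim I_{d+t} = |L^{[t]}|$ for all $t \ge 0$.
\end{proposition}

\begin{proof}
  We use induction on $n$.  Proposition~\ref{prop:lift} applies with
  $j = n-1$, and equality holds throughout \eqref{eq:chain}.  Hence
  \begin{equation}
    \label{eq:equalities}
    (I' : \ell)_d = I'_d \qquad \text{and} \qquad \dim \overline{R}_1
    \overline{V} = |\Lex_{n-1}(\overline{V})^+| = |\overline{L}{}^+|.
  \end{equation}
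  We claim that $\overline{I} := \llrr{\overline{V}}$ is linearly
  presented and that $\dim \overline{I}_{d+t} =
  |\overline{L}{}^{[t]}|$ for all $t \ge 0$.

  If $n = 1$, then $\overline{R} = \kk'[x_0]/\llrr{x_0^e}$ and $d \ge
  e-1$.  Lemma~\ref{lem:blocks}(ii) and Proposition~\ref{prop:lift}
  give $\overline{V} = \overline{R}_d$.  So $\overline{I}$ is zero or
  the socle, and the claim is clear.

  If $n \ge 2$, then $\overline{L}$ is long of type $(\beta', e)$, by
  Lemma~\ref{lem:blocks}(ii).  Any larger segment has type $(\gamma,
  \tau)$ with $\gamma \prec \beta'$, so it has a strictly larger
  shadow, by Lemma~\ref{lem:blocks}(i).  Therefore
  \eqref{eq:equalities} forces $\Lex_{n-1}(\overline{V}) =
  \overline{L}$.  It follows that the segment
  $\Lex_{n-2}(\overline{V})$ of $\Gamma^{n-1}_{n-2}$ is also long of
  type $(\beta', e)$.  By Lemma~\ref{lem:blocks}(i), the iterated
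  shadows of both segments all have type $(\beta', e)$, so they have
  equal sizes in each degree.  The induction hypothesis now applies to
  $\overline{V} \subseteq \overline{R}_d$ and proves the claim.

  By Lemma~\ref{lem:syzygies}, the ideal $I'$ is linearly presented,
  and so is $I$.  The same lemma gives $\dim I_{t+1} = \dim I_t + \dim
  \overline{I}_{t+1}$, for $t \ge d$.  By Lemma~\ref{lem:shadow}(iii),
  the sizes of the iterated shadows of $L$ obey the same recursion.
\end{proof}

\section{Classifying Hilbert Functions on Hypersurfaces}
\label{ch:classify}

We can now show that the growth of all linear systems on $X$ is
governed by the congruence.

\begin{theorem}
  \label{thm:equivalence}
  Let $f \in S$ be a nonzero form of degree $e$ over a field of
  characteristic $0$, and let $0 \le j \le n$.  The following are
  equivalent:
  \begin{enumerate}
  \item Every homogeneous ideal containing $f$ has the Hilbert
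    function of $\llrr{x_j^e} + L$, for some lex-segment ideal $L$.
  \item Every subscheme $Z \subseteq X$ satisfies $\nabla^{n-j} \hp_Z
    \in \cQ$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:Mj}, we must show that \propM{j} and \propD{j} are
  equivalent.  Both hold when $n = 0$, so let $n \ge 1$.

  Assume \propD{j}.  We argue by induction on $n$, over all fields of
  characteristic $0$ at once.  If $j < n$, then $\overline{R}$
  satisfies \propD{j} by Lemma~\ref{lem:descent}, hence \propM{j} by
  induction.  Proposition~\ref{prop:lift} then gives \propM{j} for
  $R$.

  Now let $j = n$.  For each $k < n$, the ring $R$ satisfies
  \propD{k}, and so does its iterated generic section in $\PP^k$.  By
  induction, that section satisfies \propM{k}.  Thus $R$ satisfies the
  hypothesis of Proposition~\ref{prop:persistence}, and it satisfies
  \propM{n-1} by Proposition~\ref{prop:lift}.  Suppose that a subspace
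  $V \subseteq R_d$ violates \propM{n}, so that
  \[
  |\Lex_{n-1}(V)^+| \le \dim R_1 V < |\Lex_n(V)^+|.
  \]
  Let $(\beta, \sigma)$ be the common type of $\Lex_{n-1}(V)$ and
  $\Lex_n(V)$.  By Lemma~\ref{lem:blocks}(i), these segments are long,
  $\sigma < e$, and the outer terms above differ by $1$.  The first
  inequality is therefore an equality.  By
  Proposition~\ref{prop:persistence}, the ideal $\llrr{V}$ has the
  Hilbert function of the ideal of $\Gamma^n_{n-1}$ generated by
  $\Lex_{n-1}(V)$.  The latter has type $(\beta, \sigma)$ in each
  degree $\ge d$, so it agrees there with $\Lambda(\beta, e-\sigma)$.
  By Lemma~\ref{lem:lexpoly}(ii), the subscheme $Z \subseteq X$
  defined by $V$ satisfies
  \[
  \hp_Z \equiv e - \sigma \pmod{\cQ}.
  \]
  As $0 < e - \sigma < e$, this contradicts \propD{n}.

  Conversely, assume \propM{j}.  We have $\hp_X = \hq_{n-1} \in \cQ$,
  so let $Z \neq X$.  If $j < n$, then $\hp_Z = \hp_a$ for some $a$.
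  In Lemma~\ref{lem:lexpoly}(ii), the first $s$ terms lie in $\cQ$ and
  the others are killed by $\nabla^{n-j}$.  If $j = n$, consider the
  types $(\beta, \sigma)$ of the graded pieces of the lexicographic
  ideal attached to $Z$.  By Lemma~\ref{lem:blocks}(i), the vector
  $\beta$ weakly decreases with the degree, so it is eventually
  constant, and then $\sigma$ eventually equals $e$.  Thus $\hp_Z$ is
  the Hilbert polynomial of $\Gamma^n_{n-1}/\Lambda(\beta, 0)$, which
  lies in $\cQ$.
\end{proof}

Smoothness enters through the next proposition.

\begin{proposition}
  \label{prop:lefschetz}
  If the partial derivatives of $f$ generate an ideal of height at
  least $2j+1$, then $R$ satisfies \propD{j}.
\end{proposition}

\begin{proof}
  The case $j = 0$ is trivial, as $\deg \hp_Z < n$.  Let $j \ge 1$ and
  $Z \subseteq X$.  Both $f$ and $Z$ are defined over a finitely
  generated subfield of $\kk$, so we may assume that $\kk =
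  \mathbb{C}$.  The singular locus of $X$ has dimension less than
  $n-2j$.  For general linear subspaces $\PP^j \subset \PP^{2j}
  \subseteq \PP^n$, the hypersurfaces $W := X \cap \PP^{2j}$ and $Y :=
  X \cap \PP^j$ are therefore smooth, and $Z \cap W$ has Hilbert
  polynomial $\nabla^{n-2j} \hp_Z$.  The sheaf $\cO_{Z \cap W}$ has a
  finite resolution by vector bundles on $W$.  Hence $\nabla^{n-j}
  \hp_Z$ is an integer combination of polynomials
  \[
  \nabla^j \chi(W, \mathcal{E}(t)) = \chi(Y, \mathcal{E}|_Y(t)),
  \]
  where $\mathcal{E}$ is a vector bundle on $W$.  We show that these
  lie in $\cQ$.

  The Lefschetz hyperplane theorem \cite[Theorem~7.4]{Mi} gives
  $\pi_i(\PP^{2j}, W) = 0$, for $i \le 2j-1$.  So the map of homotopy
  classes $[T, W] \to [T, \PP^{2j}]$ is bijective for every CW complex
  $T$ of dimension at most $2j-2$.  This applies to $T = Y$ and to $T
  = \PP^{j-1}$.  By cellular approximation, the inclusion $Y \to
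  \PP^{2j}$ is homotopic to a continuous map $\varphi \colon Y \to
  \PP^{j-1} \subset \PP^{2j}$.  By surjectivity, the inclusion
  $\PP^{j-1} \to \PP^{2j}$ is homotopic to a continuous map $\psi
  \colon \PP^{j-1} \to W$.  By injectivity, the inclusion $Y \to W$ is
  homotopic to $\psi \varphi$.

  Thus $\mathcal{E}|_Y \cong \varphi^* \psi^* \mathcal{E}$ and
  $\cO_Y(1) \cong \varphi^* \cO(1)$ as topological bundles.  The
  powers of $\cO(1)$ generate the topological $K$-group of
  $\PP^{j-1}$, so $\operatorname{ch}(\mathcal{E}|_Y) = \sum_k c_k
  \operatorname{ch}(\cO_Y(k))$ for some $c_k \in \ZZ$.
  Hirzebruch--Riemann--Roch now gives $\chi(Y, \mathcal{E}|_Y(t)) =
  \sum_k c_k \, \hq_{j-1}(t+k) \in \cQ$.
\end{proof}

It remains to realize the lexicographic Hilbert functions.

\begin{lemma}
  \label{lem:realize}
  Let $j < n$, and suppose that $f \equiv \lambda_1 \dotsb \lambda_e$
  modulo $\llrr{x_0, \dotsc, x_{j-1}}$, where each $\lambda_i - x_j$
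  is a linear form in $x_{j+1}, \dotsc, x_n$.  Then every
  lexicographic ideal $\Lambda \subseteq \Gamma^n_j$ has the Hilbert
  function of an ideal of $R$.
\end{lemma}

\begin{proof}
  Let $P$ be the polynomial ring in the variables other than $x_j$.
  As $f$ is monic in $x_j$, the rule $x_j^c \mapsto \lambda_1 \dotsb
  \lambda_c$, for $0 \le c < e$, defines an isomorphism of graded
  $P$-modules $\theta \colon \Gamma^n_j \to R$.  We show that
  $\theta(\Lambda)$ is an ideal.  Write a monomial of $\Lambda$ as $v
  = x^\alpha x_j^c x^\gamma$, where $x^\alpha$ involves the variables
  before $x_j$ and $x^\gamma$ those after it.  It suffices to check
  that $\lambda_{c+1} \theta(v) \in \theta(\Lambda)$.  If $c+1 < e$,
  then this product is $\theta(x_j v)$.  If $c+1 = e$, then it lies in
  $\sum_{i<j} x^\alpha x_i R = \theta \bigl( \sum_{i<j} x^\alpha x_i
  \Gamma^n_j \bigr)$.  Each monomial of degree $\deg v + 1$ in the
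  last sum is larger than $x_n v \in \Lambda$, so it belongs to
  $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
  Let $j := \lfloor n/2 \rfloor$.  The partial derivatives of a
  nonsingular form generate an ideal of height $n+1 \ge 2j+1$.  So the
  first claim follows from Proposition~\ref{prop:lefschetz} and
  Theorem~\ref{thm:equivalence}.

  For the second, write $f = z_0^e + \dotsb + z_n^e$ and choose
  $\zeta$ with $\zeta^e = -1$.  Take $x_i := z_{2i} - \zeta z_{2i+1}$
  for $i < j$, take $x_j := z_{2j}$, and let $x_{j+1}, \dotsc, x_n$ be
  the $z_k$ with $k$ odd.  Modulo $\llrr{x_0, \dotsc, x_{j-1}}$, the
  form $f$ equals $z_{2j}^e$ or $z_{2j}^e + z_{2j+1}^e$.  Thus
  Lemma~\ref{lem:realize} applies.
\end{proof}

\begin{example}
  Let $I \subset \kk[x_0, \dotsc, x_4]$ contain a quintic, and suppose
  that $\dim (S/I)_{10} = 65$.  Macaulay's bound $\dim (S/I)_{11} \le
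  75$ is attained by a plane curve of degree $10$.  If the quintic is
  nonsingular, then the sharp bound is $72$.  Indeed, the ideal
  $\Lambda(0,1,2,1) \subset \Gamma^4_2$ is generated in degrees up to
  $4$, and it has $\hf_a(10) = 45 + 10 + 9 + 1$ and $\hf_a(11) = 50 +
  11 + 10 + 1$.
\end{example}

\begin{example}
  Theorem~\ref{thm:equivalence} can improve on
  Theorem~\ref{thm:main1}.  Let $X \subset \PP^3_{\mathbb{C}}$ be a
  smooth surface whose Picard group is generated by $\cO_X(1)$, such
  as a very general surface of degree $e \ge 4$.  Every curve on $X$
  has degree divisible by $e$, so \propD{2} holds.  Binary forms
  factor, so Lemma~\ref{lem:realize} applies with $j = 2$ in general
  coordinates.  The Hilbert functions of ideals containing $f$ are
  therefore exactly those of the ideals $\llrr{x_2^e} + L$.
\end{example}

\section{Hilbert Schemes of Smooth Hypersurfaces}
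\label{ch:hilb}

We finish by translating the classification into statements about
subschemes.  The proof of (ii) below follows Green's proof \cite{Gr}
of Gotzmann's theorem.

\begin{proposition}
  \label{prop:subschemes}
  Let $\kk$ have characteristic $0$, let $R$ satisfy \propD{j} for
  some $j < n$, and let $Z \subsetneq X$.
  \begin{enumerate}
  \item We have $\hp_Z = \hp_a$ for a unique $a$, and $\hf_Z(t) \ge
    \hf_a(t)$ for all $t$.
  \item The ideal sheaf $\cI_Z \subseteq \cO_{\PP^n}$ is
    $\rho(a)$-regular.
  \item If $j \le n-2$ and $a_{n-1} = 0$, then $\hf_Z = \hf_a$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Part (i) follows from Theorem~\ref{thm:equivalence} and
  Lemma~\ref{lem:lexpoly}(i).

  For $n \ge 2$, the ring $\overline{R}$ satisfies \propD{k} with $k
  := \min(j, n-2)$, by Lemma~\ref{lem:descent}.  By
  Lemma~\ref{lem:lexpoly}(ii), the vector attached to $\overline{Z}$
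  in $\Gamma^{n-1}_k$ is $\bar{a} = (a_0, \dotsc, a_{n-2})$ if $j \le
  n-2$, and is $\bar{a} = (a_0, \dotsc, a_{n-3}, 0)$ if $j = n-1$.  In
  both cases $\rho(\bar{a}) \le \rho := \rho(a)$.

  We prove (ii) by induction on $n$.  The sheaf $\cI_{\overline{Z}}$
  is $\rho$-regular, trivially so if $n = 1$.  Over $\kk'$, we have
  exact sequences
  \[
  0 \longrightarrow \cI_Z(t-1) \longrightarrow \cI_Z(t)
  \longrightarrow \cI_{\overline{Z}}(t) \longrightarrow 0.
  \]
  With Serre vanishing, they give $H^i(\cI_Z(t)) = 0$ for $i \ge 2$
  and $t \ge \rho - i$.  Taking $t = \rho - 1$, we obtain
  \[
  h^1(\cI_Z(t)) = \hp_Z(t) - \hf_Z(t) \le \hp_a(t) - \hf_a(t) = 0,
  \]
  by (i) and Lemma~\ref{lem:lexpoly}(iii).

  In the situation of (iii), the variable $x_n$ is a nonzerodivisor
  modulo $\Lambda(a)$, and setting it to zero turns $\Lambda(a)$ into
  $\Lambda(\bar{a})$.  Applying (i) to $\overline{Z}$ gives $\nabla
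  \hf_Z \ge \hf_{\overline{Z}} \ge \hf_{\bar{a}} = \nabla \hf_a$.  So
  $\hf_Z - \hf_a$ is weakly increasing.  It vanishes for $t < 0$ and
  for $t \gg 0$, hence everywhere.
\end{proof}

From now on, $\kk$ is algebraically closed, $X$ is smooth, and $j :=
\lfloor n/2 \rfloor$, so that $m = n-j-1$.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
  Lemma~\ref{lem:lexpoly}(ii) gives a bijection between the vectors
  $a$ and the data $(s; b_1, \dotsc, b_r)$ in the statement.  The
  expression and the regularity bound follow from
  Propositions~\ref{prop:lefschetz} and~\ref{prop:subschemes}.  The
  last claim follows from Theorem~\ref{thm:main1}.
\end{proof}

\begin{corollary}
  \label{cor:castelnuovo}
  Let $n \ge 2$, and let $Z \subsetneq X$ have dimension $b \ge m$ and
  degree $\delta = qe + \epsilon$, where $0 \le \epsilon < e$.  For $t
  \gg 0$, we have
  \[
  \hp_Z(t) \ge \sum_{k=1}^{q} \hq_b(t-k+1) + \sum_{k=q+1}^{q+\epsilon}
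  \binom{t+b-k+1}{b}.
  \]
  In particular, a one-dimensional subscheme of degree $\delta$ on a
  smooth hypersurface of degree $e$ in $\PP^4$ has arithmetic genus at
  most
  \[
  \frac{\delta^2}{2e} + \frac{(e-4)\delta}{2} + 1 -
  \frac{\epsilon(e-\epsilon)(e-1)}{2e}.
  \]
  These bounds are attained on the Fermat hypersurface.
\end{corollary}

\begin{proof}
  Comparing leading coefficients shows that the displayed sum consists
  of the terms of degree $b$ in \eqref{eq:gotzmann}; in particular,
  $\epsilon = 0$ if $b > m$.  The remaining terms are eventually
  positive, and the sum is itself of the form \eqref{eq:gotzmann}.
  For $b = 1$, its constant term is $-\frac{1}{2} qe(q+e-4) -
  q\epsilon - \frac{1}{2}\epsilon(\epsilon-3)$, which gives the genus
  bound.
\end{proof}

On $\PP^n$, the condition $b_r > 0$ makes the Hilbert scheme
irreducible \cite{St20}.  On $X$, the binomial terms of
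\eqref{eq:gotzmann} involve linear subspaces, whose families depend on
$X$.  The following is independent of the chosen hypersurface.  Its
proof produces analogues of the residual flags of \cite{SS}.

\begin{corollary}
  \label{cor:irreducible}
  Let $n \ge 3$, and let $\hp \neq 0$ be as in \eqref{eq:gotzmann}.
  If $b_r > 0$, then all subschemes parametrized by $\hilb^{\hp}(X)$
  have the same Hilbert function.  If $r = s$, then $\hilb^{\hp}(X)$
  is nonempty and irreducible.
\end{corollary}

\begin{proof}
  As $j \le n-2$, the first claim is
  Proposition~\ref{prop:subschemes}(iii).  For the second, we have
  $\hp = \hp_a$ with $a = (a_0, \dotsc, a_{j-1}, 0, \dotsc, 0)$.  To
  allow induction on $j$, we assume only that $1 \le j \le n-2$ and
  that the partial derivatives of $f$ generate an ideal of height at
  least $2j+1$.  Restricting $f$ to any hyperplane lowers this height
  by at most $2$, and a form for which it is at least $3$ is
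  irreducible.  So $R/\llrr{y_1, \dotsc, y_l}$ is a domain, for any $l
  \le j-1$ independent linear forms $y_i$.

  Consider the ideals
  \begin{equation}
    \label{eq:flag}
    \llrr{g_0 y_1, \; g_0 g_1 y_2, \; \dotsc, \; g_0 \dotsb g_{j-2}
      y_{j-1}, \; g_0 \dotsb g_{j-1}} \subseteq R,
  \end{equation}
  where $y_1, \dotsc, y_{j-1}$ are independent linear forms and $g_l$
  is a form of degree $a_l$ that is nonzero in $R/\llrr{y_1, \dotsc,
    y_l}$.  Their quotients all have Hilbert function $\hf_a$.  They
  thus form a flat family over a nonempty open subset of an affine
  space.  It suffices to show that each saturated ideal $I \subseteq
  R$ whose quotient has Hilbert polynomial $\hp_a$ is of this form.

  If $j = 1$, then $I$ contains a nonzero form $g_0$ of degree $a_0$,
  by Proposition~\ref{prop:subschemes}(iii), and comparing Hilbert
  functions gives $I = \llrr{g_0}$.  If $j \ge 2$, then $R$ is a
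  hypersurface ring that is regular in codimension $3$, so it is
  factorial \cite[XI, Corollaire~3.14]{SGA}.  Write $I = g_0 J$, where
  the saturated ideal $J$ lies in no prime of height $1$.  Comparing
  leading coefficients gives $\deg g_0 = a_0$, so the vector attached
  to $J$ is $(0, a_1, \dotsc, a_{n-1})$.  By
  Proposition~\ref{prop:subschemes}(iii), $J$ contains a nonzero
  linear form $y_1$.  The induction hypothesis, applied to the image
  of $J$ in $R/\llrr{y_1}$, shows that $I$ has the form
  \eqref{eq:flag}.
\end{proof}

\begin{remark}
  Our classification is exact for the class of all smooth
  hypersurfaces of degree $e$, and for each one satisfying the
  hypothesis of Lemma~\ref{lem:realize}.  On other smooth
  hypersurfaces, some of the listed functions can fail to occur; for
  instance, a general threefold of degree at least $6$ contains no
  line.  Characteristic $0$ is used in Propositions~\ref{prop:lift}
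  and~\ref{prop:lefschetz}, and we do not know whether
  Theorem~\ref{thm:main1} holds in positive characteristic.
\end{remark}

\begin{thebibliography}{AFKPS}

\bibitem[AFKPS]{AFKPS} S.~Alexandrov, S.~Feyzbakhsh, A.~Klemm,
  B.~Pioline, and T.~Schimannek, \emph{Quantum geometry, stability and
    modularity}, Commun. Number Theory Phys. \textbf{18} (2024).

\bibitem[BS]{BS} D.~Bayer and M.~Stillman, \emph{A criterion for
  detecting $m$-regularity}, Invent. Math. \textbf{87} (1987).

\bibitem[BGM]{BGM} A.~Bigatti, A.~V. Geramita, and J.~C. Migliore,
  \emph{Geometric consequences of extremal behavior in a theorem of
    Macaulay}, Trans. Amer. Math. Soc. \textbf{346} (1994).

\bibitem[CK]{CK} G.~Caviglia and M.~Kummini, \emph{Poset embeddings of
  Hilbert functions}, Math. Z. \textbf{274} (2013).

\bibitem[CL]{CL} G.~F. Clements and B.~Lindstr\"om, \emph{A
  generalization of a combinatorial theorem of Macaulay}, J. Combin.
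  Theory \textbf{7} (1969).

\bibitem[DRS]{DRS} V.~Di~Gennaro, A.~Rapagnetta, and P.~Sabatino,
  \emph{On the genus of a curve in a projective $3$-fold},
  arXiv:2601.17852.

\bibitem[GMP]{GMP} V.~Gasharov, S.~Murai, and I.~Peeva, \emph{Hilbert
  schemes and maximal Betti numbers over Veronese rings}, Math. Z.
  \textbf{267} (2011).

\bibitem[Go]{Go} G.~Gotzmann, \emph{Eine Bedingung f\"ur die Flachheit
  und das Hilbertpolynom eines graduierten Ringes}, Math. Z.
  \textbf{158} (1978).

\bibitem[Gr]{Gr} M.~Green, \emph{Restrictions of linear series to
  hyperplanes, and some results of Macaulay and Gotzmann}, Lecture
  Notes in Math. \textbf{1389}, Springer, 1989.

\bibitem[GP]{GP} L.~Gruson and C.~Peskine, \emph{Genre des courbes de
  l'espace projectif}, Lecture Notes in Math. \textbf{687}, Springer,
  1978.

\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Generalized divisors on
  Gorenstein curves and a theorem of Noether}, J. Math. Kyoto Univ.
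  \textbf{26} (1986).

\bibitem[LLPZ]{LLPZ} C.~Li, Z.~Liu, A.~Perry, and X.~Zhao,
  \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius},
  arXiv:2610.18595.

\bibitem[Liu]{Liu} Z.~Liu, \emph{Castelnuovo bound for curves in
  projective 3-folds}, arXiv:2407.20161.

\bibitem[LR]{LR} Z.~Liu and Y.~Ruan, \emph{Castelnuovo bound and
  higher genus Gromov--Witten invariants of quintic 3-folds},
  arXiv:2210.13411.

\bibitem[Mac]{Mac} F.~S. Macaulay, \emph{Some properties of
  enumeration in the theory of modular systems}, Proc. London Math.
  Soc. \textbf{26} (1927).

\bibitem[Mi]{Mi} J.~Milnor, \emph{Morse theory}, Ann. of Math. Stud.
  \textbf{51}, Princeton Univ. Press, 1963.

\bibitem[OAI]{OAI} OpenAI, \emph{Commuting division-coefficient forms
  and the Artinian Eisenbud--Green--Harris conjecture}, preprint,
  2026, github.com/openai/math.

\bibitem[Qu]{Qu} D.~Quillen, \emph{Higher algebraic $K$-theory I},
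  Lecture Notes in Math. \textbf{341}, Springer, 1973.

\bibitem[Ra]{Ra} R.~Ramkumar, \emph{Hilbert schemes with two Borel
  fixed points}, J. Algebra \textbf{617} (2023).

\bibitem[SGA2]{SGA} A.~Grothendieck, \emph{Cohomologie locale des
  faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et
  globaux}, North-Holland, 1968.

\bibitem[SS]{SS} R.~Skjelnes and G.~G. Smith, \emph{Smooth Hilbert
  schemes: their classification and geometry}, J. Reine Angew. Math.
  \textbf{794} (2023).

\bibitem[St20]{St20} A.~P. Staal, \emph{The ubiquity of smooth Hilbert
  schemes}, Math. Z. \textbf{296} (2020).

\bibitem[St21]{St21} A.~P. Staal, \emph{Hilbert schemes with two
  Borel-fixed points in arbitrary characteristic}, arXiv preprint,
  2021.

\end{thebibliography}

\end{document}
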